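# Stability of the elliptic Harnack inequality for non-local Dirichlet forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scale-invariant elliptic Harnack inequality is stable under bounded perturbations of the diffusion part and of the jump measure. This holds for every regular symmetric Dirichlet form without killing on a complete, locally compact geodesic space. We assume no volume doubling, no scaling, and no bound or regularity for the jump measure. This extends the Barlow–Murugan stability theorem from diffusions to processes with jumps. We also prove that the Green operators of the two forms are comparable.

## 1. Introduction

### 1.1 Results

Let $(M,d)$ be a complete, locally compact geodesic metric space with more than one point, so that closed balls are compact. Balls are open, and $\lambda B$ is the concentric dilate of $B$. Let $m$ be a Radon measure with full support. Let $(\mathcal E,\mathcal F)$ be a regular symmetric Dirichlet form on $L^2(M,m)$ without killing part:
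$$\mathcal E(u,v)=\int_M d\Gamma^c(u,v)+\frac12\iint \Delta u\,\Delta v\,dJ,\qquad \Delta u(x,y)=u(x)-u(y).\tag{1.1}$$
Either term may vanish, and $J$ may be singular. Let $(\mathcal E',\mathcal F)$ be a second such form, with
$$\Lambda^{-1}\Gamma^c(u,u)\le \Gamma'^c(u,u)\le\Lambda\Gamma^c(u,u)\quad(u\in\mathcal F),\qquad \Lambda^{-1}J\le J'\le \Lambda J.\tag{1.2}$$
By the domination principle [LJ], the first condition just says that the strongly local parts are comparable.

Write $\mathcal F_b=\mathcal F\cap L^\infty$, and let $\mathcal F_U$ consist of the elements of $\mathcal F$ that vanish quasi-everywhere (q.e.) off the open set $U$. A function $u\in\mathcal F$ is *harmonic* in $U$ if $\mathcal E(u,\varphi)=0$ for all $\varphi\in\mathcal F_U$. It is *superharmonic* in $U$ if $\mathcal E(u,\varphi)\ge0$ for all $0\le\varphi\in\mathcal F_U$.

Fix $\bar R\in(0,\infty]$. The form satisfies the **elliptic Harnack inequality** (EHI) if there are $\delta_0\in(0,1)$ and $C_0$ such that
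$$\operatorname*{ess\,sup}_{\delta_0B}u\le C_0\operatorname*{ess\,inf}_{\delta_0B}u$$
whenever $B$ is a ball of radius less than $\bar R$ and $u\in\mathcal F_b$ is non-negative on $M$ and harmonic in $B$. By Lemma 2.1, this is equivalent to the usual probabilistic formulation, which allows unbounded $u$.

**Theorem 1.** *If $\mathcal E$ satisfies EHI and (1.2) holds, then $\mathcal E'$ satisfies EHI. The constants depend only on $\delta_0,C_0,\Lambda$.*

Call a ball *admissible* if it is contained in a ball of radius less than $\bar R\wedge\frac14\operatorname{diam}M$. Let $G_D$ and $G'_D$ be the Green operators of the two forms in $D$.

**Theorem 2.** *Under the same assumptions there is $C=C(\delta_0,C_0,\Lambda)$ with the following property. Put $\kappa=10^{-8}$. For every admissible ball $D$ and every smooth measure $\nu$ carried by $\kappa D$,*
$$C^{-1}G_D\nu\le G'_D\nu\le C\,G_D\nu\qquad\text{q.e. on }\kappa D.$$

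The following special case of Theorem 1 is a non-local counterpart of Moser's theorem [Mo].

**Corollary 3.** *Let $\Pi$ be a symmetric Lévy measure on $\mathbb R^n$, and let $a(x,y)$ be symmetric, Borel, and bounded between positive constants. Then*
$$\iint (u(x+z)-u(x))^2\,a(x,x+z)\,\Pi(dz)\,dx$$
*satisfies EHI if and only if the symmetric pure jump Lévy process with Lévy measure $\Pi$ does.*

For example, let $\Pi$ be non-degenerate and $\alpha$-stable with $\alpha<n$. By [BS], EHI for measurable coefficients $a$ is then equivalent to the relative Kato condition
$$\int_{B(y,1/2)}|y-z|^{\alpha-n}\,\Pi(dz)\le C\,\Pi(B(y,1/2)),\qquad |y|>1.$$

**Corollary 4.** *On a connected graph with its graph metric, let $c(x,y)\ge0$ be symmetric conductances of arbitrary range. Assume that $0<c(x):=\sum_yc(x,y)<\infty$, and that for some $p_0>0$ we have $c(x,y)\ge p_0c(x)$ for all neighbours $x\sim y$. If the associated random walk satisfies EHI, so does the walk associated with any symmetric $c'\asymp c$.*

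Hypothesis (1.2) cannot be weakened to $\mathcal E'\asymp\mathcal E$. The process with independent $\alpha$-stable coordinates fails EHI [BC], although its form is comparable to the isotropic one. We do not treat killing or general non-geodesic spaces.

### 1.2 Earlier work

For local forms, the stability of EHI was a long-standing problem. After work of Bass [B], it was solved by Barlow and Murugan [BM]. Barlow, Chen and Murugan [BCM] removed the auxiliary regularity hypotheses, on geodesic spaces and on doubling spaces.

For non-local forms, Chen, Kumagai and Wang [CKW1] proved the stability of the *parabolic* Harnack inequality. That inequality is strictly stronger than EHI: it forces a space-time scaling and a pointwise upper bound on the jump kernel. In [CKW2] they gave a stable characterization of EHI under the following assumptions:

- volume doubling and reverse doubling;
- regular scaling of capacities, and existence of Green functions;
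- two-sided pointwise bounds on the jump kernel.

They note that continuity of paths is crucial in [BM], and leave open whether the global regularity assumptions can be relaxed for non-local forms.

Stability has been unclear even for Lévy processes. Malmquist [Ma] recently proved that EHI survives bounded perturbations of certain subordinate Brownian motions, within the class of isotropic unimodal Lévy processes. The recent solutions of the resistance conjecture [E] and of its stable-like analogue [Mu] concern forms with a space-time scaling.

To our knowledge, Theorem 1 is the first stability theorem for EHI with no structural assumption on the jumps. When $J=0$ it gives a new proof of the theorem of [BM, BCM] on geodesic spaces.

### 1.3 Method

We construct no doubling measure and use no Poincaré or Sobolev inequality. Instead, we measure an $\mathcal E'$-harmonic function by its maximum along the paths of the unperturbed process. Section 4 proves a Caccioppoli inequality for this maximal function. We iterate it over blocks of scales chosen by hitting probabilities, and quasi-additivity of capacity supplies the gain. Sections 5–7 deduce Theorem 2, and Section 8 deduces Theorem 1.

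We borrow several classical ideas: De Giorgi's truncations, the adaptive levels of Kilpeläinen and Malý [KM], Wiener's test, Maz'ya's capacitary inequality, and Moser's logarithm in the non-local form used in [CKW1]. Harnack chains for Green functions are used as in [BM]. Theorem 2 is an analogue of the Littman–Stampacchia–Weinberger theorem [LSW].

## 2. Preliminaries

From now on $\mathcal E$ satisfies EHI. Constants in $\lesssim$ and $\asymp$ depend only on $\delta_0,C_0,\Lambda$ and on any displayed subscripts. Primes always refer to $\mathcal E'$.

We use standard Dirichlet form theory [FOT, CF]. The two forms have the same polar sets and smooth measures. Elements of $\mathcal F$ are represented by quasi-continuous Borel versions. Inequalities between functions hold q.e. unless a point is specified. We write $\mathcal E(u)=\mathcal E(u,u)$, and $|\nu|$ for total mass.

### 2.1 Two identities

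Formula (1.1) extends $\mathcal E$ to the algebra $\mathcal F_b+\mathbb R$. The measure $\Gamma^c(u)=\Gamma^c(u,u)$ obeys the Leibniz and chain rules and charges no level set of $u$. Neither $\Gamma^c(u)$ nor the marginals of $J$ charge polar sets. Put
$$\Gamma(\psi)(dx)=\Gamma^c(\psi)(dx)+\frac12\int_y(\Delta\psi)^2J(dx,dy),\qquad (Js)(dx)=\int_y s(y)\,J(dx,dy),$$
$$Q(a,\psi)=\int a^2\,d\Gamma^c(\psi)+\frac12\iint a(x)a(y)(\Delta\psi)^2\,dJ.$$
Expanding the integrands gives, for $a,\varphi,\psi\in\mathcal F_b+\mathbb R$,
$$\int\varphi\,d\Gamma(\psi)=\mathcal E(\psi,\psi\varphi)-\tfrac12\mathcal E(\psi^2,\varphi),\tag{2.1}$$
$$\mathcal E(a\psi)=\mathcal E(a,a\psi^2)+Q(a,\psi).\tag{2.2}$$
Identity (2.2) also holds with $J$ restricted to a set $V\times V$.

### 2.2 Harmonic measure

Let $X$ be the Hunt process of $\mathcal E$. Set $\tau_U=\inf\{t\ge0:X_t\notin U\}$ and $H_Uf(x)=\mathbb E_xf(X_{\tau_U})$.

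**Lemma 2.1.** *There is a properly exceptional set $\mathcal N$ such that, for every admissible ball $B$, we have $\tau_B<\infty$ almost surely from every point outside $\mathcal N$, and*
$$H_Bf(x)\lesssim H_Bf(y),\qquad x,y\in\tfrac12B\setminus\mathcal N,\tag{H}$$
*for all universally measurable $f\ge0$.*

*Proof.* The function $p=\mathbb P_\cdot(\tau_B=\infty)$ lies in $L^2$ and is invariant under the killed semigroup. Thus $p\in\mathcal F_B$ and $\mathcal E(p)=0$, so $p$ is harmonic everywhere. The set of points near which $p=0$ a.e. is non-empty and open, and it is closed by EHI. Hence $p=0$ q.e.

For $0\le f\in\mathcal F\cap C_c(M)$, the function $H_Bf$ lies in $\mathcal F_b$ and is harmonic in $B$. Apply EHI to a countable uniformly dense family of such $f$, and to the sufficiently small balls with rational radii and centres in a countable dense set. Outside one properly exceptional set, the exit distributions of each such ball $B$ from any two points of $\delta_0B$ are then comparable.

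For general $B$ we have $H_Bf=H_{\tilde B}H_Bf$ whenever $\tilde B\subset B$. Chaining a bounded number of balls along geodesics to the centre gives (H). ∎

We also call $h\ge0$ harmonic in $B$ when $h=H_Bh$.

### 2.3 Potentials

Let $D$ be admissible. The part of $\mathcal E$ on $D$ is transient by Lemma 2.1, and hence so is the part of $\mathcal E'$. We drop the subscript $D$ when it is clear. For smooth measures on $D$ put $I(\mu,\nu)=\int G\mu\,d\nu=I(\nu,\mu)$ and $I(\nu)=I(\nu,\nu)$. We use the following standard facts, which hold for both forms.

**(P1)** We have $I(\nu)=\sup_{0\le\varphi\in\mathcal F_D}\big(2\int\varphi\,d\nu-\mathcal E(\varphi)\big)$, and hence $I'(\nu)\asymp I(\nu)$. If $\nu$ is finite and $G\nu$ is bounded, then $G\nu\in\mathcal F_D$ and $\mathcal E(G\nu,\varphi)=\int\varphi\,d\nu$ for $\varphi\in\mathcal F_D$.

**(P2)** For open $U\subset D$ and $\varphi\in\mathcal F_b$, the function $H_U\varphi$ is the unique element of $\varphi+\mathcal F_U$ that is harmonic in $U$. The operator $H_U$ is an $\mathcal E$-orthogonal projection, and $G\nu=G_U\nu+H_UG\nu$.

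**(P3)** (Lévy system.) If $s\ge0$ vanishes on $U$, then $G_U(Js)\le H_Us$ on $U$. Equality holds if $s$ vanishes near $\overline U$.

**(P4)** For Borel $S\Subset D$, let $e_S(x)=\mathbb P_x(X_t\in S\text{ for some }0\le t<\tau_D)$. Then $e_S=G\mu_S$ for a measure $\mu_S$ on $\overline S$, and
$$|\mu_S|=\mathcal E(e_S)=\operatorname{Cap}(S)=\inf\{\mathcal E(\varphi):\varphi\in\mathcal F_D,\ \varphi\ge1\text{ on }S\}.$$

**(P5)** If $\nu$ is carried by a compact set on which $G\nu\le T$, then $G\nu\le T$ on $M$. Whenever $G\nu\le T$, we have $\nu(S)\le\int G\nu\,d\mu_S\le T\operatorname{Cap}(S)$.

**(P6)** For $w\ge0$ vanishing off $D$, put $\mathcal C(w)=\int_0^\infty\operatorname{Cap}(\{w>t\})\,dt$. Then $\mathcal C(\varphi^2)\lesssim\mathcal E(\varphi)$ for $\varphi\in\mathcal F_D$ [FOT, §2.4].

Let $\mathcal M$ be the set of finite smooth measures with compact support in $D$ for which $G\nu$ and $G'\nu$ are bounded. Every smooth measure on $D$ is an increasing limit of measures in $\mathcal M$.

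For Borel $w\ge0$ on $M$, define the maximal function
$$\Phi_D[w](x)=\mathbb E_x\Big[\sup_{0\le t\le\tau_D}w(X_t)\Big].$$
It is subadditive in $w$, and increasing in both $w$ and $D$. It is harmonic in each ball contained in $D$ on which $w=0$. If $w$ has compact support in $D$, then $\Phi[w]=\int_0^\infty e_{\{w>t\}}\,dt$. Since $\int e_S\,d\mu_K=\int e_K\,d\mu_S\le\operatorname{Cap}(S)$, such $w$ satisfy
$$\int\Phi[w]\,d\mu_K\le\mathcal C(w).\tag{2.3}$$

**Lemma 2.2.** *For Borel $K\Subset D$, Borel $w\ge0$ and $\varphi\in\mathcal F_D$,*
$$\int_Mw\,d\Gamma(e_K)\le2\int\Phi[w]\,d\mu_K,\qquad\int\varphi^2\,d\Gamma(e_K)\lesssim\mathcal E(\varphi).$$

*Proof.* For compact $S\subset D$, (2.1) gives
$$\Gamma(e_K)(S)\le\int e_S\,d\Gamma(e_K)=\int e_Ke_S\,d\mu_K-\tfrac12\int e_K^2\,d\mu_S\le\int e_S\,d\mu_K\le\operatorname{Cap}(S).$$
Together with (P6), this proves the second assertion. For $S\subset D^c$, (P3) gives
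$$\Gamma(e_K)(S)=\tfrac12\int e_K^2\,d(J1_S)\le\int G(J1_S)\,d\mu_K\le\int H_D1_S\,d\mu_K.$$
So the first assertion holds for indicator functions. Integrate over the level sets of $w$. ∎

## 3. The Green operator at one scale

Call a ball $B$ *deep* in $D$ if $10B\subset D$.

**Lemma 3.1.** *For each ball $B=B(o,r)$ deep in $D$ there is a number $g=g_D(B)\ge0$ with*
$$g\operatorname{Cap}(\overline B)\le1\tag{3.1}$$
*and with the following properties, for $0<\varepsilon<1$.*

*(a) If $\nu$ is a finite smooth measure on $\overline B$, then $G\nu(x)\asymp_\varepsilon g|\nu|$ for q.e. $x\in\overline B$ with $d(x,\operatorname{supp}\nu)\ge\varepsilon r$.*

*(b) If $x\in\overline B\setminus\mathcal N$ and $w\ge0$ vanishes outside $\overline B\setminus B(x,\varepsilon r)$, then $\Phi[w](x)\asymp_\varepsilon g\,\mathcal C(w)$.*

*(c) If $\tilde B\subset B$ is deep and has radius at least $\varepsilon r$, then $g_D(\tilde B)\asymp_\varepsilon g$.*

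*Proof.* Choose $p$ with $d(o,p)=4r$. By (H), the numbers $I(\mu,\nu)$ are mutually comparable as $\mu,\nu$ range over smooth probability measures on $\overline B$ and $B(p,r)$ respectively. Let $g$ be one of them, with $\mu=\mu_{\overline B}/\operatorname{Cap}(\overline B)$. Then (3.1) holds.

Let $x,y\in\overline B$ with $d(x,y)\ge\varepsilon r$, labelled so that $d(y,p)\le d(x,p)$. Move $y$ to $p$ along a geodesic. After it has travelled a length $t$, its distance from $x$ is at least $\max(t,\varepsilon r-t)\ge\varepsilon r/2$. Then move $x$ to $o$ along a geodesic. Both paths stay in $\overline{5B}$, and their total length is at most $6r$.

Attach to each moving point a smooth probability measure carried within distance $\varepsilon r/100$ of it, and move in steps of at most that length. By (H) and the symmetry of $I$, each step changes the mutual energy by a bounded factor. So any two such measures near $x$ and $y$ have mutual energy $\asymp_\varepsilon g$.

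Cutting $\nu$ into small pieces and using (H) near $x$ gives (a). Taking $\nu=\mu_S$ and applying (H) to $e_S$ gives (b) for $w=1_S$, and hence for all $w$. For (c), apply (a) in both balls to one configuration in $\tilde B$. ∎

## 4. Local boundedness

Throughout the rest of the paper, $\delta=2^{-12}$.

Let $U$ be an admissible ball. Let $u\ge0$ be a bounded Borel function on $M$ that agrees on $U$ with an element of $\mathcal F_b+\mathbb R$. For $l\ge0$, put
$$u_l=(u-l)_+\ \text{ on }U,\qquad u_l=u\ \text{ on }U^c.$$
We write $u\in DG(U,\Lambda_1)$ if
$$\mathcal E(\psi u_l)\le\Lambda_1Q(u_l,\psi)\qquad\text{for all }l\ge0\text{ and all bounded }0\le\psi\in\mathcal F_{\frac12U}.\tag{4.1}$$

If $0\le u\in\mathcal F_b$ is $\mathcal E'$-harmonic in $U$, then $u\in DG(U,\Lambda^2)$. Indeed, $a=(u-l)_+$ satisfies $\mathcal E'(a,a\psi^2)\le\mathcal E'(u,a\psi^2)=0$. So (2.2) gives $\mathcal E'(a\psi)\le Q'(a,\psi)\le Q'(u_l,\psi)$.

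In this section constants may also depend on $\Lambda_1$.

**Proposition 4.1.** *If $u\in DG(U,\Lambda_1)$ and $z\in\delta U\setminus\mathcal N$, then*
$$u^2\lesssim\big(H_Uu(z)\big)^2+\Phi_U[u^21_{U\setminus2\delta U}](z)\qquad\text{on }\delta U.\tag{4.2}$$
*Consequently, if $U$ is deep in an admissible ball $D$, Lemma 3.1(b) gives*
$$u\lesssim H_Uu(z)+\big(g_D(U)\,\mathcal C_D(u^21_U)\big)^{1/2}\qquad\text{on }\delta U.\tag{4.3}$$

For the proof, fix $T>0$ with $H_Uu\le T$ on $\frac12U\setminus\mathcal N$, and set
$$w_l=u_l^2\ \text{ on }U,\qquad w_l=Tu\ \text{ on }U^c.$$
The functions $w_l$ decrease in $l$.

### 4.1 A Caccioppoli inequality

**Lemma 4.2.** *For each ball $D\subset\frac12U$ and each Borel set $K\Subset D$,*
$$\mathcal C_D(w_l1_K)\lesssim\int\Phi_D[w_l1_{K^c}]\,d\mu_K.$$

*Proof.* Put $\psi=e_K$, $a=u_l$, $w=w_l$ and $\zeta=\psi a$, and let $0<\varepsilon<1$. We estimate $Q(a,\psi)$.

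The measure $\Gamma^c(\psi)$ is carried by $D\setminus K$. Pairs in $K\times K$ or $U^c\times U^c$ contribute nothing. Up to symmetry, the remaining pairs satisfy
$$a(x)a(y)\le\begin{cases}\frac12\big(w(x)+w(y)\big),&x,y\in U\setminus K,\\ \varepsilon\zeta(x)^2+\varepsilon^{-1}w(y),&x\in K,\ y\in U\setminus K,\\ \varepsilon T^{-1}a(x)^2u(y)+\varepsilon^{-1}w(y),&x\in U,\ y\notin U.\end{cases}$$
In the last case $\Delta\psi=\psi(x)$. With $f=1_DJ(u1_{U^c})$, we obtain
$$Q(a,\psi)\lesssim\varepsilon\int\zeta^2\,d\Gamma(\psi)+\frac\varepsilon T\int\zeta^2\,df+\frac1\varepsilon\int_{K^c}w\,d\Gamma(\psi).$$
By (P3), $G_Df\le T$. So Lemma 2.2, (P5) and (P6) bound the first two terms by $C\varepsilon\mathcal E(\zeta)$. For small $\varepsilon$, (4.1) and Lemma 2.2 now give
$$\mathcal E(\zeta)\lesssim\int\Phi[w1_{K^c}]\,d\mu_K.$$
Since $w1_K\le\zeta^2$, (P6) finishes the proof. ∎

### 4.2 Estimates on annuli

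In the next four lemmas, fix $x\notin\mathcal N$ and $D=B(x,R)\subset\frac12U$. Potentials and capacities refer to $D$. Put
$$r_j=2^{-j}R,\qquad B_j=B(x,r_j),\qquad A_j=B_j\setminus B_{j+1},$$
and $g_j=g_D(B_j)$ for $j\ge4$. Define
$$a_j(l)=\Phi[w_l1_{B_j^c}](x),\qquad n_j(l)=\Phi[w_l1_{A_j}](x),\qquad p_j=e_{A_j}(x),$$
and $\tilde n_j=n_{j-1}+n_j+n_{j+1}$. Note that $n_{j-1}\le a_j\le a_{j+1}\le a_j+n_j$.

**Lemma 4.3.** *For $j\ge6$ we have $g_j\,\mathcal C(w_l1_{B_j})\lesssim a_j(l)$. Hence $n_j$, $a_{j+1}$ and $\tilde n_j$ are all $\lesssim a_j$.*

*Proof.* Apply Lemma 4.2 with $K=B_j$, and split $K^c$ at $4B_j$. By (H) and (3.1),
$$g_j\int\Phi[w_l1_{(4B_j)^c}]\,d\mu_K\lesssim a_j\,g_j\operatorname{Cap}(K)\le a_j.$$
By (2.3) and Lemma 3.1,
$$g_j\int\Phi[w_l1_{4B_j\setminus B_j}]\,d\mu_K\le g_j\,\mathcal C(w_l1_{4B_j\setminus B_j})\lesssim a_j.$$
The remaining assertions follow from Lemma 3.1(b). ∎

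The next lemma replaces the Sobolev inequality.

**Lemma 4.4.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that, if $j\ge8$, $\lambda>0$ and $\lambda^2\ge C_\varepsilon a_j(l)$, then*
$$n_j(l+\lambda)\le\varepsilon\,\tilde n_j(l).$$

*Proof.* Write $a=a_j(l)$, $\tilde n=\tilde n_j(l)$, $\tilde A=A_{j-1}\cup A_j\cup A_{j+1}$ and $Z=\{u>l+\lambda\}\cap\tilde A$. Then
$$\lambda^2g_j\operatorname{Cap}(Z)\le g_j\,\mathcal C(w_l1_{\tilde A})\lesssim\tilde n\lesssim a.\tag{4.4}$$
Fix a positive integer $N$, and put
$$\varrho(y)=\frac{8N}{r_j}\operatorname{dist}\big(d(x,y),[r_j/2,r_j]\big),\qquad K_i=\{\varrho\le i\},\qquad S_i=K_i\setminus K_{i-1}.$$
Then $A_j\subset K_0\subset K_N\subset\tilde A$. Points whose $\varrho$-values differ by at least $1$ are at distance at least $r_j/(8N)$.

We claim that if $a/\lambda^2$ is small enough in terms of $N$, then every Borel set $Y\subset Z\cap K_N$ satisfies
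$$\sum_{i=1}^N\operatorname{Cap}(Y\cap S_i)\le12\operatorname{Cap}(Y).\tag{4.5}$$
Let $\mu_i$ be the restriction of $\mu_Y$ to $\{i-2<\varrho\le i+1\}$. By Lemma 3.1(a) and (4.4),
$$G(\mu_Y-\mu_i)\le C_N\,g_j\operatorname{Cap}(Z)\le\tfrac12\qquad\text{on }S_i.$$
Thus $G\mu_i\ge\frac12$ on $Y\cap S_i$, and so $\operatorname{Cap}(Y\cap S_i)\le4I(\mu_i)\le4|\mu_i|$. Since $\sum_i|\mu_i|\le3\operatorname{Cap}(Y)$, the claim follows.

Apply (4.5) to the level sets of $w_{l+\lambda}1_{K_N}$ and integrate. For some $i\in\{1,\dots,N\}$ we get
$$\mathcal C(w_{l+\lambda}1_{S_i})\le\frac{12}N\,\mathcal C(w_l1_{\tilde A}).\tag{4.6}$$
We also have
$$\Phi[w_l1_{K_i^c}]\le C_N\,a\qquad\text{on }K_{i-1}.\tag{4.7}$$
Indeed, the part of $w_l$ outside $B_{j-2}$ contributes $\lesssim a_{j-2}(l)\le a$, by (H). The part in $B_{j-2}\setminus K_i$ contributes $\lesssim_N g_{j-2}\,\mathcal C(w_l1_{B_{j-2}})\lesssim a$, by Lemmas 3.1(b) and 4.3.

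Take $K=Z\cap K_{i-1}$. Then
$$w_{l+\lambda}1_{A_j}\le w_{l+\lambda}1_K,\qquad w_{l+\lambda}1_{K^c}\le w_{l+\lambda}1_{S_i}+w_l1_{K_i^c}.$$
Lemma 4.2, together with (2.3), (4.4), (4.6) and (4.7), gives
$$n_j(l+\lambda)\lesssim g_j\,\mathcal C(w_{l+\lambda}1_{S_i})+C_N\,a\,g_j\operatorname{Cap}(Z)\lesssim\Big(\frac1N+C_N\frac a{\lambda^2}\Big)\tilde n.$$
Choose $N$ large, and then $C_\varepsilon$ large. ∎

**Lemma 4.5.** *Let $k\ge8$ and $F=\overline{B_8}\setminus B_{k+1}$. If $\sum_{j=8}^kp_j\le2$, then $e_F(x)\gtrsim\sum_{j=8}^kp_j$.*

*Proof.* All summation indices lie in $[8,k]$. If $j\le i-3$, then (H) gives $e_{A_j}\lesssim p_j$ on $\overline{B_i}\setminus\mathcal N$. Therefore
$$\sum_{j\le i+2}e_{A_j}\lesssim1\qquad\text{on }\overline{B_i}\setminus\mathcal N.\tag{4.8}$$
Let $\nu_i=\sum_{j\ge i+3}\mu_{A_j}$. By symmetry and (4.8),
$$I(\nu_i)\le2\sum_{j\ge i+3}\int\sum_{q\le j}e_{A_q}\,d\mu_{A_j}\lesssim|\nu_i|.$$
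By Cauchy–Schwarz, $|\nu_i|^2=I(\nu_i,\mu_{B_i})^2\le I(\nu_i)\operatorname{Cap}(B_i)$. Hence $|\nu_i|\lesssim\operatorname{Cap}(B_i)$.

If $y\notin\mathcal N$ and $r_{i+1}\le d(x,y)\le r_i$, Lemma 3.1 now gives
$$\sum_{j\ge i+3}e_{A_j}(y)\lesssim g_i|\nu_i|\lesssim1.$$
Combined with (4.8), this shows that $\sum_je_{A_j}\lesssim1$ on $F\setminus\mathcal N$. The strong Markov property at the entrance time of $F$ completes the proof. ∎

### 4.3 The iteration

Put $\theta(D,l)=\alpha+2\beta$, where
$$\alpha=H_Dw_l(x),\qquad\beta=\Phi_D[w_l1_{D\setminus2^{-8}D}](x).$$

**Lemma 4.6.** *There are constants $c\in(0,1)$ and $C$ such that, with $\theta=\theta(D,l)$, one of the following holds.*

*(i) $\Phi_D[w_l1_{M\setminus\{x\}}](x)\le2\theta$.*

*(ii) There are $\tilde D=B(x,\tilde R)$ with $\tilde R\le R/2$, and $\tilde l\in[l,l+C\sqrt\theta]$, such that*
$$\theta(\tilde D,\tilde l)\le(1-c)\theta,\qquad\mathbb P_x(\tau_{\tilde D}<\tau_D)\ge c.$$

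*Proof.* Quantities without an argument are taken at level $l$. We have $a_8\le\theta$. If $\theta=0$, then all $a_j$ vanish by Lemma 4.3, and (i) holds. So assume $\theta>0$.

Since $w_l\le2w_{l+\lambda}+2\lambda^2$ on $D$, Lemma 4.4 gives
$$n_j\le2\varepsilon\tilde n_j+2C_\varepsilon a_jp_j,\qquad j\ge8.$$
Let $\Sigma_k=\sum_{j=8}^kn_j$. Then $a_{k+1}\le\theta+\Sigma_k$, and $\sum_{j=8}^k\tilde n_j\lesssim\theta+\Sigma_k$ by Lemma 4.3. Hence
$$\Sigma_k\le\Big(C\varepsilon+2C_\varepsilon\sum_{j=8}^kp_j\Big)(\theta+\Sigma_k).$$
Fixing $\varepsilon$ small, we find a constant $\eta\in(0,1)$ such that
$$\sum_{j=8}^kp_j\le\eta\quad\Longrightarrow\quad\Sigma_k\le\theta\ \text{ and }\ a_{k+1}\le2\theta.\tag{4.9}$$
If the hypothesis of (4.9) holds for every $k$, then (i) follows by monotone convergence.

Otherwise let $k\ge8$ be the first index at which it fails, and put $\tilde D=B_{k+1}$. Then $\eta<\sum_{j=8}^kp_j\le2$, so Lemma 4.5 gives
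$$\mathbb P_x(\tau_{\tilde D}<\tau_D)\ge e_F(x)\gtrsim1.$$
By (H), $H_Dw_l\gtrsim\alpha$ on $F\setminus\mathcal N$. Stopping on entrance to $F$, we obtain a constant $\gamma\in(0,\frac12]$ with
$$\mathbb E_x\big[w_l(X_{\tau_D});\ \tau_{\tilde D}=\tau_D\big]\le(1-\gamma)\alpha.\tag{4.10}$$

By the choice of $k$, we have $\Sigma_{k-1}\le\theta$ and $a_k\le2\theta$. A bounded number of applications of Lemma 4.3 gives $a_{k+9}\lesssim\theta$ and $\sum_{j=8}^{k+8}\tilde n_j\lesssim\theta$. So for $\tilde l=l+C\sqrt\theta$ with $C$ large, Lemma 4.4 yields
$$\sum_{j=8}^{k+8}n_j(\tilde l)\le\gamma\theta/6.\tag{4.11}$$

On leaving $\tilde D$, the process lands in $D^c$, in $D\setminus B_8$, or in one of $A_8,\dots,A_k$. Write $\theta(\tilde D,\tilde l)=\tilde\alpha+2\tilde\beta$. Then (4.10) and (4.11) give
$$\tilde\alpha\le(1-\gamma)\alpha+\beta+\gamma\theta/6,\qquad\tilde\beta\le\gamma\theta/6.$$
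Since $\gamma\le\frac12$, we conclude that $\theta(\tilde D,\tilde l)\le(1-\gamma/2)\theta$. ∎

*Proof of Proposition 4.1.* For $x\in\delta U\setminus\mathcal N$, let $D_0$ be the ball about $x$ whose radius is a quarter of that of $U$. Then $2\delta U\subset2^{-8}D_0$ and $D_0\subset\frac12U$. By (H),
$$\theta(D_0,0)\le\Theta:=C\big(T^2+\Phi_U[u^21_{U\setminus2\delta U}](z)\big).$$
Apply Lemma 4.6 repeatedly, for as long as (ii) holds. This produces balls $D_i$ and levels $l_i$ with
$$\theta(D_i,l_i)\le(1-c)^i\Theta,\qquad l_i\le l_*:=C\sqrt\Theta.$$
The level $l_*$ does not depend on $x$. Write $w=w_{l_*}$.

*Suppose the procedure never stops.* Then $\tau_{D_i}\downarrow\tau:=\inf\{t:X_t\ne x\}$. By Blumenthal's law, either $\tau=0$ almost surely or $\tau>0$ almost surely. In the second case the strong Markov property gives $X_\tau\ne x$, so $\tau_{D_i}=\tau$ for all large $i$. This contradicts $\mathbb P_x(\tau_{D_{i+1}}<\tau_{D_i})\ge c$. Thus $\tau=0$. Quasi-continuous functions are right-continuous along paths from q.e. starting point. So for q.e. such $x$,
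$$w(x)=\lim_iH_{D_i}w(x)=0.$$

*Suppose the procedure stops.* Then
$$\Phi_D[w1_{M\setminus\{x\}}](x)\le2\Theta\tag{4.12}$$
for some ball $D\ni x$ from a fixed countable base of balls in $\frac12U$. For each $D$ in this base, let $Z_D$ be the set of $x\in D\setminus\mathcal N$ that satisfy (4.12) and $w(x)>C_1\Theta$. This set is universally measurable. If $K\subset Z_D$ is compact, then $\Phi_D[w1_{K^c}]\le2\Theta$ on $K$, so Lemma 4.2 gives
$$C_1\Theta\operatorname{Cap}_D(K)\lesssim\Theta\operatorname{Cap}_D(K).$$
For large $C_1$, this forces $K$ to be polar. Hence $m(Z_D)=0$.

We have shown that $u\lesssim\sqrt\Theta$ a.e. on $\delta U$, and hence q.e. Finally, let $T$ decrease to $\sup_{\frac12U\setminus\mathcal N}H_Uu$, which is $\lesssim H_Uu(z)$ by (H). ∎

## 5. The upper bound for the Green operator

**Lemma 5.1.** *Let $U$ be deep in an admissible ball $D$, and let $g=g_D(U)$.*

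*(a) If $0\le\varphi\in\mathcal F_D$ is bounded, then $H_U\varphi\lesssim\sqrt{g\,\mathcal E(\varphi)}$ on $\frac12U$, and $H'_U\varphi\lesssim\sqrt{g\,\mathcal E(\varphi)}$ on $\delta U$.*

*(b) If $\nu\in\mathcal M$ is a probability measure on $\delta U$, then $\mathcal E(H_UG\nu)\lesssim g$ and $\mathcal E(H'_UG'\nu)\lesssim g$.*

*(c) If $0\le s\in\mathcal F_b$ vanishes near $\overline{10U}$, then $H'_Us\lesssim H_{10U}s$ on $\delta U$.*

*Proof.* Let $\nu$ be as in (b). By Lemma 3.1, $H_UG\nu\le G\nu\lesssim g$ on $\frac12U\setminus\frac14U$. By (H), $H_UG\nu\lesssim g$ on all of $\frac12U$. Therefore
$$\mathcal E(H_UG\nu)=\int H_UG\nu\,d\nu\lesssim g,\qquad\int H_U\varphi\,d\nu=\mathcal E(\varphi,H_UG\nu)\lesssim\sqrt{g\,\mathcal E(\varphi)}.$$
Together with (H), this proves the unprimed parts of (a) and (b).

The function $u=H'_U\varphi$ satisfies $H_Uu=H_U\varphi$ and $\mathcal E(u)\lesssim\mathcal E(\varphi)$. So (4.3) and (P6) give the primed part of (a). Applying this to $\varphi=H'_UG'\nu$ gives $\mathcal E'(\varphi)=\int\varphi\,d\nu\lesssim\sqrt{g\,\mathcal E(\varphi)}$, which completes (b).

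For (c) we may take $D=10U$. Let $T=\sup_{5U\setminus\mathcal N}H_Ds$ and $f=1_UJs$. By (P3) and (P5), $Gf\le T$ and $I(f)\le T^2\operatorname{Cap}(U)$. Let $u=H'_Us$. Then $u1_U=G'_U(J's)$, so
$$g\,\mathcal E(u1_U)\lesssim g\,I(f)\le T^2.$$
Also $H_Uu=H_Us\le T$ on $U$. Now (4.3) gives $u\lesssim T$ on $\delta U$, and (H) gives $T\lesssim H_Ds$ there. ∎

The Green operator may have a singular part on the diagonal, as it does for compound Poisson processes. The next lemma deals with this.

**Lemma 5.2.** *Let $(I_1,I_2)$ be $(I,I')$ or $(I',I)$, with Green operators $G_1,G_2$. Let $B\subset D$ be a ball and let $\varepsilon>0$. Suppose that $I_1(\mu,\nu)\lesssim I_2(\mu,\nu)$ whenever $x,y\in B$, $r=d(x,y)>0$, and $\mu,\nu\in\mathcal M$ are carried by $B(x,\varepsilon r)$ and $B(y,\varepsilon r)$. Then $G_1\nu\lesssim G_2\nu$ on $B$ for all smooth $\nu$ carried by $B$.*

*Proof.* By cutting into small pieces, the inequality $I_1\lesssim I_2$ holds for measures in $\mathcal M$ with disjoint compact supports in $B$. By inner regularity, it holds for mutually singular ones.

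For general $\mu,\nu\in\mathcal M$ on $B$, partition $B$ into Borel sets $P_k$, $k\in\mathbb Z\cup\{\pm\infty\}$, such that
$$2^k\nu\le\mu\le2^{k+1}\nu\ \text{ on }P_k\quad(k\in\mathbb Z),\qquad\mu(P_{-\infty})=\nu(P_\infty)=0.$$
Let $\mu_k,\nu_k$ be the restrictions to $P_k$. The pairs $(\mu_j,\nu_k)$ with $j\ne k$ are mutually singular. For $j=k\in\mathbb Z$, (P1) gives
$$I_1(\mu_k,\nu_k)\le2^{k+1}I_1(\nu_k)\lesssim2^kI_2(\nu_k)\le I_2(\mu_k,\nu_k).$$
Summing gives $I_1(\mu,\nu)\lesssim I_2(\mu,\nu)$. Every non-polar Borel subset of $B$ carries a non-zero $\mu\in\mathcal M$, so $G_1\nu\lesssim G_2\nu$ on $B$. General $\nu$ follow by monotone convergence. ∎

**Proposition 5.3.** *If $D$ is admissible and $\nu$ is a smooth measure on $\frac1{100}D$, then $G'\nu\lesssim G\nu$ on $\frac1{100}D$.*

*Proof.* Let $x,y\in\frac1{100}D$ and $r=d(x,y)>0$. Put $U_1=B(x,r/40)$, $U_2=B(y,r/40)$ and $g=g_D(B(x,2r))$. Let $\mu,\nu\in\mathcal M$ be probability measures on $\delta U_1$ and $\delta U_2$. Then $I(\mu,\nu)\asymp g\asymp g_D(U_i)$.

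Put $s=G'_{U_2}\nu$. Since $G'\nu$ is $\mathcal E'$-harmonic in $U_1$, (P2) gives
$$I'(\mu,\nu)=\int H'_{U_1}s\,d\mu+\int H'_{U_1}\big(H'_{U_2}G'\nu\big)\,d\mu.$$
The second term is $\lesssim g$ by Lemma 5.1(a) and (b).

For the first term, put $\tilde s=G_{10U_1}\mu\le G\mu$. Using (P3), and Lemma 5.1(c) twice,
$$\begin{aligned}\int H'_{U_1}s\,d\mu&\lesssim\int H_{10U_1}s\,d\mu=\int\tilde s\,d(Js)\asymp\int s\,d(J'\tilde s)\\&=\int H'_{U_2}\tilde s\,d\nu\lesssim\int H_{10U_2}\tilde s\,d\nu\le I(\mu,\nu).\end{aligned}$$
Now apply Lemma 5.2. ∎

## 6. Lower bounds for supersolutions

**Lemma 6.1.** *Let $V$ be deep in an admissible ball $D$, and let $0<b<1$. Let $0\le v\in\mathcal F_b$ be $\mathcal E'$-superharmonic in $D$. Let $\nu$ be a finite smooth measure on $D$ such that $h=G_D\nu$ satisfies*
$$h\le1,\qquad h\ge b\ \text{ on }V,\qquad g_D(V)\,|\nu|\le1/b.$$
*Assume either that $\nu$ is carried by $\{v\ge b\}$, or that $\nu\le J(v1_{D^c})$. Then $v\gtrsim_b1$ on $\delta V$.*

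*Proof.* For $0<\varepsilon<1$, put $v_\varepsilon=v+\varepsilon$, $\ell=\log(b/v_\varepsilon)$ and $L=\ell_+$. No constant below depends on $\varepsilon$.

*Step 1: $\mathcal E(hL)\lesssim|\nu|$.* By (2.2) and superharmonicity, $Q'(v_\varepsilon,h/v_\varepsilon)\le\mathcal E'(h)$. Hence
$$Q(v_\varepsilon,h/v_\varepsilon)\lesssim\mathcal E(h)\le|\nu|.\tag{6.1}$$
Applying the inequality $st(\log s-\log t)^2\le(s-t)^2$ twice gives
$$h(x)h(y)(\Delta\ell)^2\le2v_\varepsilon(x)v_\varepsilon(y)\big(\Delta(h/v_\varepsilon)\big)^2+2(\Delta h)^2.$$
The chain rule gives $h^2\Gamma^c(\ell)\le2v_\varepsilon^2\Gamma^c(h/v_\varepsilon)+2\Gamma^c(h)$. So $Q(h,L)\le Q(h,\ell)\lesssim|\nu|$.

By (2.2),
$$\mathcal E(hL)=\int hL^2\,d\nu+Q(h,L).$$
If $\nu$ is carried by $\{v\ge b\}$, the integral vanishes. If $\nu\le J(v1_{D^c})$, the pairs in $D\times D^c$ in (6.1) give $\int h^2v_\varepsilon^{-1}\,d\nu\lesssim|\nu|$. Since $hL^2\le1+h^2L^4\lesssim1+h^2/v_\varepsilon$, Step 1 follows.

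*Step 2: the function $u$ equal to $L$ on $V$ and to $1+hL$ on $V^c$ belongs to $DG(V,Cb^{-2})$.* Let $l\ge0$, and let $0\le\psi\in\mathcal F_{\frac12V}$ be bounded. Put $a=(L-l)_+$, $\zeta=\psi a$ and $\varphi=\psi^2a$. Let $\mathcal E_V$ and $\mathcal E'_V$ denote the forms with the jump measure restricted to $V\times V$.

We expand the inequality $\mathcal E'(v_\varepsilon,\varphi/v_\varepsilon)\ge0$. From $1-t\le-\log t$ we get $\Delta v_\varepsilon\,\Delta(\varphi/v_\varepsilon)\le-\Delta\ell\,\Delta\varphi$, and the chain rule gives the analogous bound for the local part. Also $\mathcal E'_V(a,\varphi)\le\mathcal E'_V(\ell,\varphi)$, because $\ell-a=\ell\wedge l$ takes its maximal value wherever $\varphi>0$. Hence
$$\mathcal E'_V(a,\varphi)\le\iint_{V\times V^c}\varphi(x)\Big(1-\frac{v_\varepsilon(y)}{v_\varepsilon(x)}\Big)\,dJ'.\tag{6.2}$$

Where $\varphi(x)>0$, the bracket is at most $1$ and at most $L(y)-a(x)$. Taking a convex combination with weight $h(y)$, it is at most
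$$1+h(y)L(y)-h(y)a(x).$$
It is also at most $1-v(y)a(x)$, since $1/v_\varepsilon\ge e^\ell\ge a$. Averaging the last two bounds, the bracket is at most
$$u(y)-\tfrac12(h+v)(y)\,a(x).$$
Insert this into (6.2) and use (2.2) for $\mathcal E'_V$. We obtain
$$\mathcal E'_V(\zeta)+\frac12\iint_{V\times V^c}\zeta(x)^2(h+v)(y)\,dJ'\le Q'(u_l,\psi).\tag{6.3}$$

On the other hand, under either assumption on $\nu$,
$$\begin{aligned}b^2\iint_{V\times V^c}\zeta(x)^2\,dJ&\le\mathcal E(h\zeta)=\int h\zeta^2\,d\nu+Q(h,\zeta)\\&\le\mathcal E_V(\zeta)+\iint_{V\times V^c}\zeta(x)^2(h+v)(y)\,dJ.\end{aligned}$$
Since $\mathcal E(\zeta)=\mathcal E_V(\zeta)+\iint_{V\times V^c}\zeta(x)^2\,dJ$, (6.3) gives $\mathcal E(\zeta)\lesssim b^{-2}Q(u_l,\psi)$.

*Step 3.* By (4.3), Lemma 5.1(a), (P6) and Step 1,
$$L\lesssim_b1+\big(g_D(V)\,\mathcal E(hL)\big)^{1/2}\lesssim_b1\qquad\text{on }\delta V.$$
Let $\varepsilon\downarrow0$. ∎

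Let $100U$ be admissible. We say that $0\le v\in\mathcal F_b$ is *normalized on $U$* if it is $\mathcal E'$-superharmonic in $100U$ and
$$v\le1\ \text{ on }10U\setminus2\delta U,\qquad H_{10U}v\le1\ \text{ on }5U.$$

**Proposition 6.2.** *Let $v$ be normalized on $U$, and let $0<b<1$. Assume one of the following.*

*(i) $H_Uv\ge b$ on a non-polar subset of $\delta U$.*

*(ii) $v$ is $\mathcal E'$-harmonic in $U$, and $v\ge b$ on a non-polar subset of $\delta U$.*

*Then $v\gtrsim_b1$ on $\delta^2U$.*

*Proof.* Let $\Psi=\Phi_U[v1_{(2\delta U)^c}]$, so that $\Psi\ge H_Uv$. In case (ii), (4.2) gives $b^2\lesssim\Psi^2+\Psi$ on $\delta U$. So in both cases, by (H), we have $\Psi\ge3b_1$ on $V:=\delta U$ for some $b_1\gtrsim_b1$.

Put $K=\{v\ge b_1\}\cap(10U\setminus2\delta U)$ and $s=v1_{(10U)^c}$. With $e_K$ taken in the domain $100U$,
$$\Psi\le b_1+e_K+H_Us\qquad\text{on }V.$$
By (H), either $e_K\gtrsim b_1$ on $V$ or $H_Us\gtrsim b_1$ on $V$.

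In the first case take $D=100U$. Choose a compact $K_0\subset K$ with $\operatorname{Cap}(K_0)\ge\frac12\operatorname{Cap}(K)$. By Lemma 3.1, $e_{K_0}\gtrsim b_1$ on $V$ and $g_D(V)\operatorname{Cap}(K_0)\lesssim1$. Apply Lemma 6.1 with $\nu=\mu_{K_0}$.

In the second case take $D=10U$, $\nu=1_UJs$ and $h=G_D\nu$. By (P3), $h\ge H_Us\gtrsim b_1$ on $V$, and $h\le H_Dv\le1$ on $5U$. By (P5), $h\le1$ on $M$ and $|\nu|\le\operatorname{Cap}_D(U)$. Thus $g_D(V)|\nu|\lesssim1$, and Lemma 6.1 applies again. ∎

## 7. Proof of Theorem 2

Only the lower bound remains. Let $x,y\in\kappa D$ and $r=d(x,y)>0$. Put
$$B=B(x,r),\qquad\hat B=10\delta^{-1}B\subset\tfrac1{100}D,\qquad g=g_D(B).$$
Let $\mu,\nu\in\mathcal M$ be probability measures on $B(x,\delta^6r)$ and $B(y,\delta^6r)$. Then $I(\mu,\nu)\asymp g$. By Lemma 5.2, it suffices to prove that
$$I'(\mu,\nu)\gtrsim g.\tag{7.1}$$
We may assume $g>0$. Every ball used below lies in $\hat B$, is deep in $D$, and has radius comparable to $r$. So its value of $g_D$ is comparable to $g$.

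**Step 1: normalization.** *Let $U$ have centre in $\overline B$ and radius in $[\delta^4r,r/1000]$. Let $\sigma\in\mathcal M$ be a probability measure on $2B$ with $\sigma(11U\setminus\delta U)=0$. Then $G'\sigma/(Cg)$ is normalized on $U$, for a suitable constant $C$.*

By Proposition 5.3 and Lemma 3.1, $G'\sigma\lesssim G\sigma\lesssim g$ on $10U\setminus2\delta U$.

The function $\varphi=H'_{\hat B}G'\sigma$ equals $G'\sigma$ off $\hat B$. So $G'\sigma\lesssim G\sigma+\varphi$ on $M$. By Lemma 5.1(a) and (b), $H_{10U}\varphi\lesssim g$ on $5U$. Finally, $H_{10U}G\sigma\le G\sigma\lesssim g$ on $5U\setminus2\delta U$, and (H) extends the bound on $H_{10U}G\sigma$ to $5U$. This proves Step 1.

**Step 2: a decomposition.** Put $U_1=B(x,r/1000)$, $U_2=B(y,r/1000)$, $W=100U_1$ and $s=G_{U_2}\nu$. Define a finite smooth measure $\omega$ on $D$ by
$$\int\varphi\,d\omega=\int H_{U_2}\varphi\,d\nu\qquad(\varphi\ge0,\ \varphi=0\text{ off }D).$$
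By symmetry and (P2), $G\omega=H_{U_2}G\nu=G\nu-s$. By (P3), $1_W\omega=1_WJs$. Since $G\nu$ is harmonic in $U_1$,
$$g\asymp I(\mu,\nu)=\int H_{U_1}s\,d\mu+\int H_{U_1}G\omega\,d\mu.\tag{7.2}$$

We will use the following consequence of Step 1 and Proposition 6.2(i). If $\sigma$ is as in Step 1 for $U=U_2$, then
$$\int G'\sigma\,d\omega\gtrsim g\quad\Longrightarrow\quad I'(\sigma,\nu)\gtrsim g.\tag{7.3}$$
Indeed, the integral on the left equals $\int H_{U_2}G'\sigma\,d\nu$, and $\nu$ is carried by $\delta^2U_2$.

**Step 3: suppose the first term in (7.2) is $\gtrsim g$.** Let $v=H'_Ws$, so that $v\ge s$. On $W$, Proposition 5.3 gives
$$v=G'_W(J's)\lesssim G'(1_W\omega)\lesssim G\omega\le G\nu.$$
Off $W$ we have $v=s\le G\nu$. Hence $v\lesssim G\nu$ on $M$, and so $v/(Cg)$ is normalized on $U_1$.

By Proposition 6.2(i), $v\gtrsim g$ on $\delta^2U_1$. Therefore
$$g\lesssim\int v\,d\mu=\int G'_W\mu\,d(J's)\lesssim\int G'\mu\,d\omega.$$
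Now (7.3) with $\sigma=\mu$ gives (7.1).

**Step 4: suppose the second term in (7.2) is $\gtrsim g$.** Lemma 5.1(a) gives $I(\omega)=\mathcal E(G\omega)\gtrsim g$, and Lemma 5.1(b) gives $I(\omega)\lesssim g$. Choose $\omega_0\in\mathcal M$ with $\omega_0\le\omega$ and $I(\omega_0)\ge\frac12I(\omega)$. Put $v=G'\omega_0$, so that $\mathcal E(v)\lesssim g$.

We check that $v/(Cg)$ is normalized on $U_2$. Lemma 5.1(a) gives $H_{10U_2}v\lesssim g$ on $5U_2$. To bound $v$ itself, split $\omega_0$ at $\hat B$.

- By Proposition 5.3, $G'(1_{\hat B}\omega_0)\lesssim G\omega\le G\nu\lesssim g$ on $10U_2\setminus2\delta U_2$.
- The function $G'(1_{\hat B^c}\omega_0)$ is $\mathcal E'$-harmonic in $\hat B$ and has energy $\lesssim g$. By Lemma 5.1(a), it is $\lesssim g$ on $\delta\hat B=10B$.

Moreover,
$$\int H_{U_2}v\,d\nu=\int v\,d\omega\ge I'(\omega_0)\gtrsim g.$$
So Proposition 6.2(i) gives $v\gtrsim g$ on $\delta^2U_2$.

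On a geodesic from $y$ to $x$, let $\tilde x$ be the point at distance $\delta^3r$ from $y$. Let $\sigma\in\mathcal M$ be a probability measure on $B(\tilde x,\delta^6r)\subset\delta^2U_2$. Then
$$\int G'\sigma\,d\omega\ge\int v\,d\sigma\gtrsim g.$$
By (7.3), $G'\nu\gtrsim g$ on a non-polar subset of $B(\tilde x,\delta^6r)$.

For $z$ on the geodesic between $\tilde x$ and $x$, let $U=B(z,\delta^4r)$. The function $G'\nu/(Cg)$ is $\mathcal E'$-harmonic in $U$, and it is normalized on $U$ by Step 1. So Proposition 6.2(ii) turns a lower bound on a non-polar subset of $B(z,\delta^6r)$ into a lower bound on that whole ball.

Apply this along a chain of at most $\delta^{-6}+1$ overlapping balls from $\tilde x$ to $x$. We get $G'\nu\gtrsim g$ on $B(x,\delta^6r)$, which proves (7.1). ∎

## 8. Proofs of Theorem 1 and Corollary 4

*Proof of Theorem 1.* Let $D$ be admissible, and let $0\le v\in\mathcal F_b$ be $\mathcal E'$-harmonic in $D$. Put $B=\frac\kappa2D$. Choose $\chi\in\mathcal F\cap C_c(D)$ with $\chi=1$ on $\overline B$, and let
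$$v_0=H'_{D\setminus\overline B}(\chi v)\in\mathcal F_D.$$
The function $v=H'_Dv$ is excessive for the $\mathcal E'$-process killed on leaving $D$, and $v_0$ is its balayage onto $\overline B$. Hence $v_0\le v$, with equality on $\overline B$, and $v_0=G'\nu$ for a finite smooth measure $\nu$ on $\overline B$.

Put $s=v-v_0$. Then $s\ge0$, and $s=0$ on $\overline B$. For $\varphi\in\mathcal F\cap C_c(B)$,
$$\int\varphi\,d\nu=\mathcal E'(v_0,\varphi)=-\mathcal E'(s,\varphi)=\int\varphi\,d(J's).$$
So $\nu=J's$ on $B$. Define
$$\tilde\nu=1_BJs+1_{\partial B}\,\nu.$$
By (1.2), $\tilde\nu\asymp\nu$. Theorem 2 gives $G\tilde\nu\asymp G'\nu=v$ on $\overline B$. In particular, $G\tilde\nu$ is bounded, by (P5).

The function $h=G\tilde\nu+s\in\mathcal F_b$ is non-negative. For $\varphi\in\mathcal F\cap C_c(B)$,
$$\mathcal E(h,\varphi)=\int\varphi\,d\tilde\nu-\int\varphi\,d(Js)=0.$$
Thus $h$ is $\mathcal E$-harmonic in $B$, and $h\asymp v$ on $B$. EHI for $\mathcal E$ now gives
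$$\operatorname*{ess\,sup}_{\delta_0B}v\lesssim\operatorname*{ess\,inf}_{\delta_0B}v.$$
This is EHI for $\mathcal E'$ on admissible balls. If $M$ is bounded, the radii in $[\frac14\operatorname{diam}M,\bar R)$ are handled by chaining a bounded number of admissible balls along geodesics. ∎

*Proof of Corollary 4.* Replace each edge $\{x,y\}$ by a unit interval carrying $c(x,y)$ times Lebesgue measure. Degrees are at most $1/p_0$, so the resulting cable system is a complete, locally compact geodesic space. Consider on it the form
$$\sum_{\text{edges }\{x,y\}}c(x,y)\int_{[x,y]}|\partial u|^2+\frac12\sum_{x\not\sim y}c(x,y)\big(u(x)-u(y)\big)^2.$$
By the $p_0$ condition, the second sum is bounded by a multiple of the squared weighted $H^1$ norm. So this is a regular Dirichlet form on the weighted $H^1$ space. The forms built from $c$ and $c'$ satisfy (1.2), and $c'$ satisfies the $p_0$ condition with a smaller constant. By Theorem 1, it remains to show that EHI for the cable form is equivalent to EHI for the walk.

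Harmonic functions on the cable system are affine on edges. At a vertex $z$, their outgoing slopes satisfy
$$\sum_{y\sim z}c(z,y)\,\partial_yu(z)+\sum_{y\not\sim z}c(z,y)\big(u(y)-u(z)\big)=0.\tag{8.1}$$
Restriction to vertices and affine extension therefore match the two notions of harmonicity, up to changing radii by a bounded amount. Also, a non-negative function that is harmonic for the walk in a finite proper subset is an increasing limit of finitely supported ones. So the two Harnack inequalities are equivalent for large radii.

For bounded radii, both inequalities hold automatically once $\delta_0$ is small. For the walk, the inner ball is then a single vertex. For the cable form, away from vertices harmonic functions are affine. If $u\ge0$ is harmonic in $B(z,\rho)$, where $z$ is a vertex and $\rho\le1$, then all slopes at $z$ are at least $-u(z)/\rho$. By (8.1), they are at most $u(z)/(p_0\rho)$. Hence
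$$\tfrac12u(z)\le u\le(1+p_0^{-1})\,u(z)\qquad\text{on }B(z,\rho/2).\qquad∎$$
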